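\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\sh}{\mathbin{\sqcup\!\sqcup}}
\newcommand{\Bor}{\mathrm{Bor}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dlog}{dlog}

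\begin{document}

\title{A characterization of $p$-adic multiple polylogarithms by one functional equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a finite extension of $\Q_p$. For each $n\geq 1$ we consider a functional equation in $2n$ variables which is the equation of the logarithm for $n=1$ and the five-term relation for $n=2$. We determine all its measurable solutions on $L$ with $p$-adic values. They form a finite-dimensional space, and each of them is a polynomial in valuations and $p$-adic multiple polylogarithms. The solutions that are new in weight $n$ are parametrized by the degree $n$ part of the free Lie algebra that governs the mixed Tate representations of $\Gal_L$. This gives a $p$-adic analogue of Bloch's characterization of the dilogarithm, and extends it to every weight.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and notation}

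\noindent Polylogarithms are defined by differential equations. Over a $p$-adic field such an equation fixes its solution only up to locally constant functions, and Coleman \cite{Col} removed the ambiguity by imposing compatibility with Frobenius. Over $\mathbb C$ the dilogarithm can also be singled out without any differential equation: by a theorem of Bloch \cite[Lecture 7]{Bl}, the Bloch--Wigner function is, up to a scalar, the only measurable solution of the five-term relation. This raises the problem of whether the $p$-adic functions are determined by functional equations alone, in weight two and in higher weight. We solve this problem for multiple polylogarithms, in every weight and over every finite extension $L$ of $\Q_p$. Put $d=[L:\Q_p]$. Our functions take values in a finite extension $E$ of $\Q_p$ such that the set $\Sigma$ of $\Q_p$-embeddings $L\hookrightarrow E$ has $d$ elements.

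\subsection*{The functional equation}
Define a formal sum of words $S(z_1,\dots,z_n)$ by $S(\emptyset)=1$ and
\begin{equation}\label{eq:S}
S(z_1,\dots,z_n)=\sum_{i=1}^n S(z_1,\dots,\widehat{z_i},\dots,z_n)\otimes[z_i-z_{i+1}]-\sum_{i=2}^n S(z_1,\dots,\widehat{z_i},\dots,z_n)\otimes[z_{i-1}-z_i],
\end{equation}
where $z_{n+1}=0$. This is the symbol of the iterated integral from $\infty$ to $0$ of the forms $\dlog(t-z_i)$. Expanding the recursion gives
\[
S(z_1,\dots,z_n)=\sum_{s\in\cS_n}\epsilon(s)\,[s_1|\cdots|s_n].
\]
Here $\cS_n$ indexes $1\cdot3\cdots(2n-1)$ terms, $\epsilon(s)=\pm1$, and $s_1,\dots,s_n$ are independent linear forms of the shape $z_i-z_j$ with $i<j\leq n+1$. Let $X_n\subset\mathbb A^n_L$ be the complement of the hyperplanes $z_i=z_j$, $i<j\leq n+1$. We study the equation
\begin{equation}\tag{$E_n$}
f(y)-f(x)=\sum_{s\in\cS_n}\epsilon(s)\,f\Big(\frac{s_1(y)}{s_1(x)},\dots,\frac{s_n(y)}{s_n(x)}\Big)
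\end{equation}
for functions $f:X_n(L)\to E$. We abbreviate the last argument to $s(y)/s(x)$. All the terms are defined on a dense Zariski open subset $Z_n$ of $X_n\times X_n$. The equation is a form of the decomposition relation of Kupers--Rudenko--Sierra \cite[Thm.~C.a]{KRS}, restricted to generic arguments.

For $n=1$ it reads $f(y)-f(x)=f(y/x)$. For $n=2$ and $f(x_1,x_2)=g(x_1/x_2)$ it becomes the five-term relation
\begin{equation}\label{eq:five}
g(x)-g(y)+g\Big(\frac yx\Big)-g\Big(\frac{1-x^{-1}}{1-y^{-1}}\Big)+g\Big(\frac{1-x}{1-y}\Big)=0.
\end{equation}
Let $\Sol_n$ be the space of Haar measurable functions $X_n(L)\to E$, taken up to equality almost everywhere, that satisfy $(E_n)$ for almost all $(x,y)$.

\subsection*{The solutions}
Let $\fg=\bigoplus_{k\geq1}\fg_k$ be the free Lie algebra over $E$ on a generator $e_0$ of degree $1$ and generators $e_{k,\tau}$ of degree $k$, for $k\geq1$ and $\tau\in\Sigma$. It is the Lie algebra of the category of mixed Tate representations of $\Gal_L$ (Remark \ref{rem:final}). For $J\subseteq\Sigma$, let $\fg^J$ be the subalgebra generated by $e_0$ and the $e_{k,\tau}$ with $\tau\in J$.

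\begin{theorem}[cf.\ Theorem \ref{thm:main}]\label{thm:intro}
For every $n\geq1$ there is an isomorphism
\[
\fg_1\oplus\cdots\oplus\fg_n\xrightarrow{\ \sim\ }\Sol_n,\qquad \xi\mapsto F_\xi,
\]
with the following properties.

(1) The function $F_\xi$ is locally $\Q_p$-analytic on $X_n(L)$ and satisfies $(E_n)$ on all of $Z_n(L)$. It is a polynomial in the functions $\val(x_i-x_j)$ and in the images under the embeddings $\tau\in\Sigma$ of the $p$-adic iterated integrals of the forms $\dlog(x_i-x_j)$, where $i<j\leq n+1$ and $x_{n+1}=0$.

(2) It is locally $J$-analytic if and only if $\xi\in\fg^J$. In particular, the only locally constant solutions are the multiples of $\val(x_n)$.
\end{theorem}

Thus $(E_n)$ forces both the differential equations of a measurable solution and its continuation along Frobenius. The dimensions are given by
\[
\prod_{k\geq1}(1-t^k)^{-\dim\fg_k}=\frac{1-t}{1-(d+2)t+t^2}.
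\]
For $L=\Q_p$ and $n=1,\dots,5$ we get $\dim\Sol_n=2,4,9,19,43$. In weight two, let $D(z)=\Li_2(z)+\frac12\log(z)\log(1-z)$ be Coleman's dilogarithm.

\begin{corollary}[cf.\ Corollary \ref{cor:five}]
The measurable solutions of \eqref{eq:five} form a space of dimension $d(d+3)/2$. It is spanned by the functions $\tau\circ D$ for $\tau\in\Sigma$, and the functions $\chi(z)\chi'(1-z)-\chi'(z)\chi(1-z)$ for continuous homomorphisms $\chi,\chi':L^\times\to E$.
\end{corollary}

Over $\mathbb C$, Goncharov \cite[\S1]{Go} proved a weight three version of Bloch's theorem for continuous functions. Over $p$-adic fields, the earlier results that we know go in the opposite direction. Coleman \cite{Col} and Wojtkowiak \cite{Wo} showed that $p$-adic polylogarithms satisfy the expected functional equations, and Elbaz-Vincent--Gangl \cite[\S6]{EG} studied the combinations for which no product terms occur. We know of no previous classification of the solutions, even in weight two. Colmez \cite{Cz} characterized $p$-adic abelian integrals by functoriality, and Vologodsky \cite[\S1.18]{Vo} proposed a similar characterization of iterated integrals. Those axioms refer to all smooth varieties at once, and we do not discuss them. For $n\geq3$, Theorem \ref{thm:intro} concerns multiple polylogarithms; it does not provide an equation for $\Li_n$ alone.

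\subsection*{Sketch of the proof}
We bound $\dim\Sol_n$ from above and then construct enough solutions.

Let $G=\GL_n(L)$ and let $\St$ be its Steinberg module as an abstract group. By work of Miller--Nagpal--Patzt, Miller--Patzt--Wilson and Charlton--Radchenko--Rudenko \cite{MNP,MPW,CRR}, the symbol $S$ generates $\St\otimes\St$. We reprove what we need of this in \S\ref{sec:words}. A solution of $(E_n)$ then gives a linear form on $H_1(G,\St\otimes\St)$. In \S\ref{sec:upper} a selection argument extends this form to a Borel cocycle. We resolve both factors $\St$ by Tits complexes and so reduce to the continuous cohomology of Levi subgroups, which is known by Casselman--Wigner \cite{CW}. Such resolutions were used by Orlik \cite{Or}, Schraen \cite{Sc} and Ding \cite[\S2.2]{Di} to compute extensions of generalized Steinberg representations. In our case the first page of the spectral sequence is a double bar construction, as in the work of Galatius--Kupers--Randal-Williams on discrete groups \cite{GKRW}, and its homology produces the free Lie algebra. The idea of using measurable cohomology is Bloch's.

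In \S\ref{sec:polylog} we let $\fg$ act on the unipotent path torsors of $X_n$ by $p$-adic Hodge theory. This gives additive cocycles on $X_n(L)$, and pairing them with $S$ gives solutions. In \S\ref{sec:class} we prove that these solutions are independent by restricting them to a punctured line. Their number is equal to the upper bound.

\subsection{Notation}
We normalize $\val$ by $\val(p)=1$ and the logarithm by $\log(p)=0$. Put $d_1=d+1$ and $d_k=d$ for $k\geq2$, so that $\fg$ has $d_k$ generators of degree $k$. The algebra $\fg$ is also graded by \emph{length}, each generator having length one. We write $\xi^{(m)}$ for the part of $\xi$ of length $m$.

A function on an open subset of $L^n$ is \emph{locally $J$-analytic} if, near each point $x^0$, it is a convergent power series in the $\tau(x_i-x_i^0)$ with $\tau\in J$. This means locally $\Q_p$-analytic for $J=\Sigma$, and locally constant for $J=\emptyset$.

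Let $V$ be the space of linear forms on $L^n$, with basis $z=(z_1,\dots,z_n)$. Let $G=\GL(V)$, and let $\cB$ be the set of ordered bases of $V$. For a set $X$ we write $\Q[X]$ for the vector space with basis $X$. The shuffle product of tensors is denoted by $\sh$.

\section{Words and the double Steinberg module}\label{sec:words}

\noindent This section is algebraic. Its results are essentially contained in \cite{MNP,MPW,CRR,KRS}, and we include proofs in the form that we need.

\subsection{Balanced words}
A \emph{word} of length $k$ is a sequence $w=[v_1|\cdots|v_k]$ of linearly independent lines in $V$. We denote a line by any non-zero vector on it. A finite $\Q$-linear combination $m=\sum m(w)w$ of words of length $k$ is \emph{balanced} if the following holds. For every $i<k$, every plane $P\subset V$ and every choice of the letters in the positions other than $i$ and $i+1$,
\begin{equation}\label{eq:bal}
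\sum_{\langle v_i,v_{i+1}\rangle=P}m(w)\big([v_i]-[v_{i+1}]\big)=0
\end{equation}
in the $\Q$-vector space on the set of lines.

For a field $K\supseteq L$ put $\Lambda_K=\Q\otimes(K^\times/L^\times)$. Formula \eqref{eq:S} defines $S(u_1,\dots,u_k)\in\Lambda_K^{\otimes k}$ for distinct non-zero $u_i\in K$. The next lemma is a symbol version of Chen's formula for the composition of paths.

\begin{lemma}\label{lem:path}
Let $m$ be balanced of length $k$, and let $x,y\in K^n$. Suppose that, for each word $[v_1|\cdots|v_k]$ occurring in $m$, the $v_i(x)$ are non-zero and the elements $u_i=v_i(y)/v_i(x)$ are distinct and non-zero. Then in $\Lambda_K^{\otimes k}$ we have
\[
\sum_w m(w)\,[v_1(y)|\cdots|v_k(y)]=\sum_w m(w)\sum_{j=0}^k[v_1(x)|\cdots|v_j(x)]\sh S(u_{j+1},\dots,u_k).
\]
\end{lemma}

\begin{proof}
We argue by induction on $k$, the case $k=0$ being empty. Let $\Theta_j(w)$ be the term of index $j$ in the inner sum. Put $\Theta_{<i}=\sum_{j<i}\Theta_j$, and let $\Theta(w)$ be the whole inner sum. Let $w_i$ be $w$ with its $i$-th letter deleted, and let $a_i=[v_i(x)]$. Separating the last tensor factor and using \eqref{eq:S}, we get
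\begin{equation}\label{eq:last}
\Theta(w)=\sum_{i=1}^k\Theta_{i-1}(w_i)\otimes a_i+\sum_{i=1}^{k-1}\big(\Theta_{<i}(w_i)-\Theta_{<i}(w_{i+1})\big)\otimes[u_i-u_{i+1}]+\Theta(w_k)\otimes[u_k].
\end{equation}
We have $[u_i-u_{i+1}]=\delta-a_i-a_{i+1}$, where $\delta=[v_i(y)v_{i+1}(x)-v_{i+1}(y)v_i(x)]$ depends only on the plane $\langle v_i,v_{i+1}\rangle$. The words $w_i$ and $w_{i+1}$ differ only in position $i$, where they have the letters $v_{i+1}$ and $v_i$. So \eqref{eq:bal} gives
\[
\sum_w m(w)\Big(\Theta_{<i}(w_i)\otimes(\delta-a_{i+1})-\Theta_{<i}(w_{i+1})\otimes(\delta-a_i)\Big)=0.
\]
After summing over $w$, we may therefore replace the $i$-th term of the second sum in \eqref{eq:last} by
\[
-\Theta_{<i}(w_i)\otimes a_i+\Theta_{<i}(w_{i+1})\otimes a_{i+1}.
\]
The last term of \eqref{eq:last} is $\Theta(w_k)\otimes[v_k(y)]-\Theta_{<k}(w_k)\otimes a_k$. The total factor in front of $a_i$ is now $(\Theta_{i-1}-\Theta_{<i}+\Theta_{<i-1})(w_i)=0$. Hence
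\[
\sum_w m(w)\Theta(w)=\sum_w m(w)\,\Theta(w_k)\otimes[v_k(y)].
\]
For a fixed last letter $v_k$, the combination $\sum m(w)w_k$ is balanced, and the induction hypothesis applies to it.
\end{proof}

For $v\in\cB$, formula \eqref{eq:S} defines a combination $S(v)$ of words of length $n$. Its letters are independent because, in the terms of index $i$, only the last letter involves $v_i$.

\begin{corollary}\label{cor:dec}
Let $m$ be balanced of length $n$, and let $x\in L^n$ be a point at which no letter of $m$ vanishes. Then
\[
m=\sum_w m(w)\,S\big(v_1/v_1(x),\dots,v_n/v_n(x)\big).
\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:path} with $K=L(z_1,\dots,z_n)$ and $y=z$. The classes $[v_i(x)]$ vanish in $\Lambda_K$, and distinct lines of $V$ are linearly independent in $\Lambda_K$.
\end{proof}

\begin{lemma}\label{lem:contr}
We have $\sum_{s\in\cS_n}\epsilon(s)[s_2|\cdots|s_n]=S(z_2,\dots,z_n)$. Consequently $\sum_s\epsilon(s)=1$, and if $g\in\Sol_{n-1}$ then $g(x_2,\dots,x_n)$ lies in $\Sol_n$.
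\end{lemma}

\begin{proof}
The case $n=1$ is clear. For $n\geq2$, delete the first letter of every word in \eqref{eq:S} and use induction. The term $i=1$ of the first sum becomes $S(z_3,\dots,z_n)\otimes[z_1-z_2]$ and cancels the term $i=2$ of the second sum. What remains is the recursion for $S(z_2,\dots,z_n)$. Repeating this $n$ times gives $\sum_s\epsilon(s)=1$. The last assertion follows because $v(y)/v(x)$ depends only on the line spanned by $v$.
\end{proof}

\subsection{The double Steinberg module}
Let $\cF_a$ be the set of flags $0=V_0\subsetneq V_1\subsetneq\cdots\subsetneq V_a=V$, for $1\leq a\leq n$. The Tits complex $T$ has terms $T_a=\Q[\cF_a]$, and its differential is the alternating sum of the maps omitting $V_i$ for $0<i<a$. By the Solomon--Tits theorem, its only homology is $\St=\ker(T_n\to T_{n-1})$. The same theorem says that the apartments containing a given complete flag form a basis of $\St$. In particular, an element of $\St$ that vanishes on all flags opposite to a given flag is zero.

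Put $M=\St\otimes\St$, and view it as a space of finitely supported functions on $\cF_n\times\cF_n$. We index the first flag $F_\bullet$ by dimension and the second flag $F'^\bullet$ by codimension. Pairs of opposite flags correspond to words of length $n$, the $k$-th letter being $F_k\cap F'^{k-1}$.

\begin{proposition}\label{prop:M}
Restriction to opposite pairs identifies $M$ with the space of balanced combinations of words of length $n$. This space contains the $S(v)$, $v\in\cB$, and is spanned by them.
\end{proposition}

\begin{proof}
(a) Restriction is injective: fix the first flag and apply the fact just recalled to the second.

(b) Let $\Phi\in M$. Fix $i$, a plane $P$ and the other letters, as in \eqref{eq:bal}. For lines $\ell,\ell'\subset P$, complete these data to two flags by
\[
F_i=\langle v_1,\dots,v_{i-1},\ell\rangle,\qquad F'^i=\langle\ell',v_{i+2},\dots,v_n\rangle .
\]
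The values of $\Phi$ form a matrix indexed by $(\ell,\ell')$ whose rows and columns have sum zero. Its off-diagonal entries are the coefficients in \eqref{eq:bal}. So the off-diagonal sum of the row $\ell$ equals that of the column $\ell$, which is \eqref{eq:bal}.

(c) Let $v\in\cB$, and put $u_i=v_i-v_{i+1}$ with $v_{n+1}=0$. For permutations $\pi$ and $\rho$, put
\[
F_k=\langle v_{\pi(1)},\dots,v_{\pi(k)}\rangle,\qquad F'^k=\langle u_{\rho(k+1)},\dots,u_{\rho(n)}\rangle .
\]
The sum of these pairs with signs $\mathrm{sgn}(\pi)\,\mathrm{sgn}(\rho)$ is a product of two apartments, so it lies in $M$. Let $i=\pi(n)$ and $j=\rho(n)$. If the flags are opposite, then $u_j\notin F_{n-1}$, so $j\in\{i,i-1\}$, and the last letter is $u_j$. Projection along $u_j$ onto $F_{n-1}$ sends the remaining $u_k$, in order, to the consecutive differences of $(v_1,\dots,\widehat{v_i},\dots,v_n,0)$. Removing the last values of $\pi$ and $\rho$ changes the sign by $(-1)^{i+j}$. Thus the restriction of our element satisfies \eqref{eq:S} and equals $S(v)$.

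(d) By Corollary \ref{cor:dec}, the $S(v)$ span the balanced combinations.
\end{proof}

Define $R$ by the exact sequence of $G$-modules
\[
0\longrightarrow R\longrightarrow\Q[\cB]\xrightarrow{\ S\ }M\longrightarrow0 .
\]
The middle term is free of rank one over $\Q[G]$. The sum of the coefficients of the words is a $G$-invariant linear form on $M$, and it takes the value $1$ on each $S(v)$ by Lemma \ref{lem:contr}. Therefore
\begin{equation}\label{eq:H1}
H_0(G,M)=\Q,\qquad H_1(G,M)\cong R_G,
\end{equation}
the second isomorphism being the connecting map. Here $G$ is an abstract group.

\section{Borel cohomology and the upper bound}\label{sec:upper}

\noindent In this section we prove that $\dim\Sol_n\leq\sum_{k\leq n}\dim\fg_k$.

\subsection{Borel cochains}
In this subsection a \emph{space} is a second countable locally compact Hausdorff space. Let $X$ and $Y$ be spaces. We call a map $u:Y\to\Q[X]$ \emph{Borel} if $Y$ has a countable Borel partition on each piece of which
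\[
u(y)=\sum_{i=1}^r c_i[u_i(y)],
\]
with fixed $r$ and $c_i\in\Q$ and with Borel maps $u_i$ to $X$. We call $u$ \emph{continuous} if the pieces can be taken open and the $u_i$ continuous. We use the same terms for the linear extension $\Q[Y]\to\Q[X]$. Both classes are stable under sums and composition.

\begin{lemma}\label{lem:lift}
Let $\partial:\Q[X']\to\Q[X]$ be continuous, and let $u:Y\to\Q[X]$ be Borel with values in the image of $\partial$. Then $u=\partial\tilde u$ for some Borel map $\tilde u:Y\to\Q[X']$.
\end{lemma}

\begin{proof}
We may assume that $u=\sum_{i=1}^r c_i[u_i]$. For $r'\geq0$ and $c'\in\Q^{r'}$, consider the set of $(x,x')\in X^r\times X'^{r'}$ such that $\sum c_i[x_i]=\partial\sum c'_j[x'_j]$. It is closed, because a non-zero formal sum with fixed coefficients stays non-zero when its points move slightly. So it is a countable union of compact sets. Enumerate all these compact sets, for all $r'$ and $c'$, as $W_1,W_2,\dots$.

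A continuous surjection of compact metrizable spaces has a Borel section \cite{FM}. Choose such a section for the projection of each $W_l$ onto its image in $X^r$. By hypothesis, $(u_i(y))_i$ lies in one of these images for every $y$. Define $\tilde u(y)$ by means of the section over the first such image.
\end{proof}

A \emph{continuous complex} is a chain complex with terms $C_j=\Q[X_j]$, $j\geq0$, and continuous differentials. The Borel functions $X_j\to E$ form a subcomplex of $\Hom_\Q(C,E)$, and we denote its cohomology by $H^*_\Bor(C)$.

\begin{lemma}\label{lem:htpy}
(1) If $C$ is a continuous complex and $H_j(C)=0$ for $j<N$, there is a Borel linear projection of $C_N$ onto its cycles.

(2) A continuous quasi-isomorphism of continuous complexes induces an isomorphism on $H^*_\Bor$.
\end{lemma}

\begin{proof}
We construct Borel linear maps $h:C_j\to C_{j+1}$ with $\partial h+h\partial=1$, for $j<N$, by induction on $j$. If $h$ is defined below degree $j$, then $1-h\partial$ sends $C_j$ to cycles, hence to boundaries, and Lemma \ref{lem:lift} lifts it. In degree $N$ the map $1-h\partial$ is the projection in (1). For (2), apply the construction in all degrees to the cone. Its complex of Borel cochains is then contractible.
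\end{proof}

\subsection{Cohomology of general linear groups}
For a $p$-adic Lie group $H$, let $H^*(H,E)$ be the Borel cohomology of its bar complex. Since $H$ is totally disconnected, this is also the continuous cohomology \cite[Thm.~1]{Wi}.

\begin{proposition}\label{prop:CW}
The K\"unneth formula holds for products of groups $\GL_m(L)$. The Poincar\'e polynomial of $H^*(\GL_m(L),E)$ is $\prod_{k=1}^m(1+t^{2k-1})^{d_k}$, and restriction to $\GL_{m-1}(L)$ is surjective.
\end{proposition}

\begin{proof}
Let $H$ be such a product, with centre $Z$ and derived group $H'$. The theorem of Casselman--Wigner \cite{CW} identifies $H^*(H',E)$ with the cohomology of the Lie algebra $\Lie(H')\otimes_{\Q_p}E$, on which $H$ acts trivially. The map $Z\times H'\to H$ has finite kernel and open image of finite index. Hence
\[
H^*(H,E)\cong{\textstyle\bigwedge^*}\Hom_{\mathrm{cont}}(Z,E)\otimes_E H^*\big(\Lie(H')\otimes_{\Q_p}E\big),
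\]
as in \cite[Cor.~3.11]{Sc}. The space $\Hom_{\mathrm{cont}}(L^\times,E)$ has dimension $d+1$, and $H^*(\mathfrak{sl}_m)$ is an exterior algebra on classes of degrees $3,5,\dots,2m-1$. This gives the first two assertions.

It also shows that $H^*(\GL_m(L),E)$ maps onto $H^*(\mathfrak{gl}_m(L)\otimes_{\Q_p}E)$, with kernel generated by the square-zero class $\val\circ\det$. This class is compatible with restriction, and $H^*(\mathfrak{gl}_m)\to H^*(\mathfrak{gl}_{m-1})$ is surjective. The last assertion follows.
\end{proof}

Put $A_{m,j}=H^j(\GL_m(L),E)^\vee$ for $m,j\geq0$. We call $m$ the \emph{rank} and $j$ the \emph{degree}. Block sum makes $A=\bigoplus A_{m,j}$ an algebra. It is graded commutative for the degree, since exchanging two blocks is a conjugation. Multiplication by the canonical generator $\sigma$ of $A_{1,0}$ is dual to restriction. By Proposition \ref{prop:CW}, $\sigma$ is not a zero divisor, and $\bar A=A/\sigma A$ satisfies
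\begin{equation}\label{eq:line}
\bar A_{m,j}=0\ \text{ for } j<2m-1,\qquad \dim\bar A_{m,2m-1}=d_m\qquad(m\geq1).
\end{equation}

Let $B^2A$ be the double bar construction, that is, the normalized total complex of the bisimplicial object $(a,b)\mapsto A^{\otimes ab}$. The tensor factors are arranged in an $a\times b$ array. The inner faces multiply two adjacent rows or columns, and the outer faces apply the augmentation to an outer row or column. The same definition applies to augmented commutative differential graded algebras.

\begin{lemma}\label{lem:bar}
The homology of $B^2A$ in rank $n$ and total degree $2n+1$ has dimension at most $\sum_{k\leq n}\dim\fg_k$.
\end{lemma}

\begin{proof}
Extend $E[\sigma]\to A$ to a quasi-isomorphism $\widetilde A\to A$, where $\widetilde A=\Sym(E\sigma\oplus Y)$ is a free graded commutative algebra with a differential that preserves the rank. We take $Y$ in positive ranks and non-negative degrees. Let $Q=E\sigma\oplus Y$ be the complex of indecomposables, and regard $Y=Q/E\sigma$ as a quotient complex.

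The functor $B^2$ preserves quasi-isomorphisms. Filter $\widetilde A$ by the powers of its augmentation ideal. This filtration is finite in each rank, and its associated graded is $\Sym(Q)$. The bisimplicial object defining $B^2\Sym(Q)$ is the symmetric algebra on the tensor product of $Q$ with the reduced chains of $S^1\wedge S^1$. In characteristic zero its homology is $\Sym(H(Q)[2])$; cf.\ \cite{Pi}. So in each rank and degree, the dimension of $H(B^2A)$ is at most that of
\begin{equation}\label{eq:sym}
\Sym\big(E\sigma[2]\oplus H(Y)[2]\big).
\end{equation}

Both $\widetilde A$ and $A$ are free over $E[\sigma]$, so $\widetilde A/\sigma\widetilde A\to\bar A$ is a quasi-isomorphism. Thus $H(Y)$ is the Andr\'e--Quillen homology of $\bar A$ with coefficients in $E$. In characteristic zero, $H(Y)[1]$ is therefore the homology of the Harrison complex \cite[\S4.2]{Lo}. That complex is the cofree Lie coalgebra on $\bar A^+[1]$, where $\bar A^+$ is the augmentation ideal. By \eqref{eq:line}, its part of rank $k$ lies in degrees $\geq2k$. Its part of degree $2k$ is built from the spaces $\bar A_{m,2m-1}[1]$, which have even degree and dimension $d_m$, so it has dimension $\dim\fg_k$.

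It follows that $H(Y)[2]$ lies in degrees $\geq2k+1$ in rank $k$, and has dimension at most $\dim\fg_k$ in degree $2k+1$. The element $\sigma[2]$ has rank $1$ and degree $2$. The part of \eqref{eq:sym} of rank $n$ and degree $2n+1$ is thus $\bigoplus_{k\leq n}\sigma[2]^{n-k}\cdot H(Y)_{k,2k-1}[2]$.
\end{proof}

\subsection{The double Tits complex}
Let $C$ be the total complex of the bar complex of $G$ with coefficients in $T\otimes T$:
\[
C_j=\bigoplus_{q+a+b=j}\Q[G^q\times\cF_a\times\cF_b].
\]
It is a continuous complex. The only homology of $T\otimes T$ is the submodule $M$ in the top degree $2n$. So the inclusion of the bar complex of $M$ gives
\begin{equation}\label{eq:HC}
H_j(C)\cong H_{j-2n}(G,M).
\end{equation}

\begin{proposition}\label{prop:ss}
We have $\dim H^{2n+1}_\Bor(C)\leq\sum_{k\leq n}\dim\fg_k$.
\end{proposition}

\begin{proof}
(a) Given $(V_\bullet,V'_\bullet)\in\cF_a\times\cF_b$, there is a decomposition $V=\bigoplus V_{ij}$ with
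\[
V_i=\bigoplus_{i'\leq i,\ j}V_{i'j},\qquad V'_j=\bigoplus_{i,\ j'\leq j}V_{ij'}.
\]
The $G$-orbits are thus indexed by the $a\times b$ matrices $m_{ij}=\dim V_{ij}$ of non-negative integers that have sum $n$ and no zero row or column. They are finite in number and locally closed. The stabilizer is $H_0\ltimes U$, where $H_0=\prod\GL(V_{ij})$ and
\[
U=1+\bigoplus\Hom(V_{ij},V_{i'j'}),
\]
the sum being over $i'\leq i$, $j'\leq j$ with $(i',j')\neq(i,j)$.

(b) Let $t$ be the central element of $H_0$ that acts on $V_{ij}$ by $2^{-i-j}$. The group $U$ has a finite central series whose quotients are $\Q$-vector spaces on which $t$ acts by positive powers of $2$. The rational homology of a $\Q$-vector space is its exterior algebra. By the Hochschild--Serre spectral sequence, $t-1$ is therefore invertible on $H_q(U,\Q)$ for $q>0$. Since $t$ is central, it acts trivially on $H_*(H_0,H_q(U,\Q))$, and so these groups vanish. Hence $H_0$ and $H_0\ltimes U$ have the same rational homology as abstract groups.

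Let $O$ be the orbit. By Shapiro's lemma, the inclusion of bar complexes $\Q[H_0^\bullet]\to\Q[G^\bullet\times O]$ is a quasi-isomorphism. By Lemma \ref{lem:htpy}~(2) and Proposition \ref{prop:CW},
\[
H^*_\Bor\big(\Q[G^\bullet\times O]\big)\cong H^*(H_0,E)\cong\Big(\bigotimes_{i,j}A_{m_{ij},*}\Big)^\vee .
\]

(c) Filter the Borel cochains of $C$ by $a+b$. A function on $G^q\times\cF_a\times\cF_b$ is Borel if and only if it is Borel on each $G^q\times O$. So the first page of the spectral sequence is the sum of the spaces in (b). Omitting a step of one flag merges two adjacent rows or columns of $(V_{ij})$, and the corresponding map of groups $H_0$ is a product of block sums. The first page is therefore the dual of the rank $n$ part of $B^2A$. Now apply Lemma \ref{lem:bar}.
\end{proof}

\subsection{From solutions to cocycles}
Call a $\Q$-linear map $\lambda:R\to E$ \emph{Borel} if $\lambda\circ u$ is a Borel function for every Borel map $u:Y\to\Q[\cB]$ with values in $R$. Let $\mathcal R_n$ be the $E$-vector space of $G$-invariant Borel linear maps $R\to E$.

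\begin{lemma}\label{lem:inj}
There is a linear injection $\Sol_n\hookrightarrow\mathcal R_n$.
\end{lemma}

\begin{proof}
Represent $f\in\Sol_n$ by a Borel function on $L^n$. For $x,y\in L^n$, define a linear form $f_{x,y}$ on the words whose letters do not vanish at $x$ by
\[
f_{x,y}([v_1|\cdots|v_n])=f\big(v_1(y)/v_1(x),\dots,v_n(y)/v_n(x)\big).
\]
A basis $v\in\cB$ defines a linear automorphism $y\mapsto v(y)$ of $L^n$, which preserves null sets. So $(E_n)$ gives
\[
f(v(y))-f(v(x))=f_{x,y}(S(v))\quad\text{for almost all }(x,y).
\]
For $r=\sum c_i[v^i]\in R$, put $f_r(y)=\sum c_if(v^i(y))$. Since $\sum c_iS(v^i)=0$, we have $f_r(y)=f_r(x)$ for almost all $(x,y)$. Thus $f_r$ is almost everywhere equal to a constant $\lambda_f(r)$.

The map $\lambda_f$ is linear, and it is $G$-invariant by a linear change of the variable $y$. If $r$ is a Borel function of a parameter, then $f_r(y)$ is jointly Borel in the parameter and in $y$. For $W\subset E$ open, we have $\lambda_f(r)\in W$ if and only if $\{y\in\mathcal O_L^n:f_r(y)\in W\}$ has full measure. This is a Borel condition by Fubini's theorem. Hence $\lambda_f\in\mathcal R_n$.

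For $x\in X_n(L)$, Corollary \ref{cor:dec} applied to $S(z)$ shows that
\[
r_x=[z]-\sum_{s\in\cS_n}\epsilon(s)\big[(s_1/s_1(x),\dots,s_n/s_n(x))\big]
\]
lies in $R$. Equation $(E_n)$ says that $f_{r_x}(y)=f(x)$ for almost all $(x,y)$. So $f(x)=\lambda_f(r_x)$ for almost all $x$, and $f\mapsto\lambda_f$ is injective.
\end{proof}

\begin{theorem}\label{thm:upper}
We have $\dim\Sol_n\leq\dim\mathcal R_n\leq\sum_{k\leq n}\dim\fg_k$.
\end{theorem}

\begin{proof}
By \eqref{eq:H1} and \eqref{eq:HC}, $\mathcal R_n$ is a subspace of $\Hom_\Q(H_{2n+1}(C),E)$. In view of Lemma \ref{lem:inj} and Proposition \ref{prop:ss}, it suffices to show that each $\lambda\in\mathcal R_n$ is induced by a Borel cocycle.

We have $H_j(C)=0$ for $j<2n$ and $H_{2n}(C)=\Q$. Adjoin to $C$ one basis element of degree $2n+1$ whose boundary generates $H_{2n}(C)$. This creates no new cycles of degree $2n+1$. So Lemma \ref{lem:htpy}~(1) gives a Borel linear projection $\rho$ of $C_{2n+1}$ onto its cycles.

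Consider the continuous maps
\[
\iota:\Q[G\times\cB]\to C_{2n+1},\quad (g,v)\mapsto g\otimes S(v),\qquad\qquad
\delta:\Q[G\times\cB]\to\Q[\cB],\quad (g,v)\mapsto[v]-[gv].
\]
Here $S(v)\in M$ is the product of apartments in the proof of Proposition \ref{prop:M}. By \eqref{eq:HC}, every cycle of degree $2n+1$ has the form $\iota(\beta)+\partial\beta'$. Then $\delta(\beta)$ lies in $R$ and represents the class of the cycle in $R_G$.

Apply Lemma \ref{lem:lift} to the map $(\beta,\beta')\mapsto\iota(\beta)+\partial\beta'$. For each basis element $c$ of $C_{2n+1}$ we obtain $\rho(c)=\iota(\beta(c))+\partial\beta'(c)$, with $\beta$ a Borel map. The function $c\mapsto\lambda(\delta\beta(c))$ is Borel. Its linear extension sends a chain $c$ to the value of $\lambda$ on the class of $\rho(c)$. It therefore vanishes on boundaries and induces $\lambda$ on $H_{2n+1}(C)$.
\end{proof}

\section{$p$-adic multiple polylogarithms}\label{sec:polylog}

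\noindent In this section we attach a solution of $(E_n)$ to each element of $\fg_n$. The principle that Lie algebra elements give functions whose functional equations have no product terms is well known; see \cite{Wo,CDG}.

\subsection{Mixed Tate representations}
A $p$-adic representation $W$ of $\Gal_L$ is \emph{mixed Tate} if it has a finite decreasing filtration by subrepresentations $W^{\geq k}$ such that $\mathrm{gr}^kW$ is a direct sum of copies of $\Q_p(k)$. This filtration is unique and functorial. Put
\[
\omega(W)=\bigoplus_k\omega_k(W),\qquad\omega_k(W)=\Hom_{\Gal_L}(\Q_p(k),\mathrm{gr}^kW).
\]
Such a representation is ordinary, hence semistable \cite{PR}. Let $L_0$ be the maximal unramified subfield of $L$. There are two splittings of the filtration; cf.\ \cite{CU}.

First, the Frobenius slopes of the graded pieces are distinct. So $D_{\mathrm{st}}(W)=L_0\otimes\omega(W)$, where $\omega_k(W)$ is the subspace on which $\varphi=p^{-k}$. The monodromy operator $N$ maps $\omega_k$ to $\omega_{k+1}$. We scale $N$ so that it equals $\val(q)$ on the Kummer extension attached to $q\in L^\times$.

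Second, $\mathrm{Fil}^{-k}D_{\mathrm{dR}}(W^{\geq k})$ maps isomorphically onto $D_{\mathrm{dR}}(\mathrm{gr}^kW)$. This gives the Hodge splitting $D_{\mathrm{dR}}(W)=L\otimes\omega(W)$.

With these identifications, $L\otimes_{L_0}D_{\mathrm{st}}(W)\xrightarrow{\sim}D_{\mathrm{dR}}(W)$ becomes a unipotent automorphism $\eta$ of $L\otimes\omega(W)$. Write $\log\eta=\sum_{k\geq1}\eta_k$, with $\eta_k$ of degree $k$. We let $\fg$ act on $E\otimes\omega(W)$ by
\[
e_0\mapsto N,\qquad e_{k,\tau}\mapsto\tau(\eta_k).
\]
All these constructions are functorial and compatible with tensor products. Hence $W\mapsto E\otimes\omega(W)$ is a tensor functor to graded $\fg$-modules.

\subsection{Path torsors}
An \emph{arrangement complement} is the complement $X$ of finitely many $L$-rational hyperplanes in an affine space. Put $\Omega(X)=\Q\otimes(\mathcal O(X)^\times/L^\times)$. An element of $\Omega(X)^{\otimes k}$ is \emph{integrable} if it is killed by each of the maps that replace two adjacent factors $u\otimes u'$ by $\dlog u\wedge\dlog u'$.

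Let $\cU_k(X)$ be the dual of the space of integrable tensors of length $k$. Then $\cU(X)=\prod_k\cU_k(X)$ is the completed enveloping algebra of the holonomy Lie algebra $\fh(X)$, which is generated by $\Omega(X)^\vee$. We extend the scalars of $\cU(X)$ and $\fh(X)$ without changing the notation. Let $\vartheta$ be the $\Omega(X)^\vee$-valued form with $\langle u,\vartheta\rangle=\dlog u$. For $z$ close to $z_0\in X(L)$, let $I(z_0,z)\in\cU(X)$ be the power series solution of $dI=I\vartheta$ with $I(z_0,z_0)=1$. Here and below, local statements are understood modulo the terms above a fixed degree.

For $x,y\in X(L)$, let $\Pi(x,y)$ be the dual of the coordinate ring of the $\Q_p$-pro-unipotent torsor of \'etale paths from $x$ to $y$ on $X_{\bar L}$. Filter it by the powers of the augmentation ideal. By \cite{Ko} and Kummer theory, its $k$-th graded piece is $\cU_k(X)\otimes\Q_p(k)$. So it is a projective limit of mixed Tate representations, and
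\[
\omega(\Pi(x,y))=\cU(X).
\]
Composition of paths corresponds to multiplication, and the coproducts correspond to each other. A morphism $u:Y\to X$ induces the map $u_*:\cU(Y)\to\cU(X)$ adjoint to the pull-back of tensors.

Let $\gamma(x,y)\in\cU(X)$ be the image of $1$ under the automorphism $\eta$ for $\Pi(x,y)$. It is the Frobenius-invariant de Rham path from $x$ to $y$. As in \cite{Bes,Vo}, we call its coordinates \emph{$p$-adic iterated integrals}. The following property is known.

\begin{proposition}\label{prop:tiny}
For $z$ close to $z_0$ we have $\gamma(x,z)=\gamma(x,z_0)I(z_0,z)$.
\end{proposition}

\begin{proof}
By \cite[Thm.~1.4]{Bet}, the $\Pi(x,z)$ are the fibres of a pro-de Rham local system whose filtered connection is the universal unipotent connection. By \cite[\S12]{De}, the latter is the trivial bundle with fibre $\cU(X)$, its horizontal sections are the solutions of $dI=I\vartheta$, and its Hodge filtration is the filtration by degree. We fix signs so that the Kummer class of a unit $u$ corresponds to $\dlog u$. This trivialization is then the Hodge splitting.

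By a theorem of Shimizu \cite{Sh} (see \cite[\S3]{BS}), parallel transport between sufficiently close fibres of a de Rham local system comes from an isomorphism of the associated $(\varphi,N)$-modules. It therefore preserves the unique $\varphi$-invariant element of augmentation one.
\end{proof}

For $\xi\in\fg$, let $\xi_{x,y}$ be the operator by which $\xi$ acts on $\omega(\Pi(x,y))$. Put
\[
c_\xi(x,y)=\xi_{x,y}(1).
\]

\begin{lemma}\label{lem:c}
(1) For $\xi\in\fg_k$ we have $c_\xi(x,y)\in\fh_k(X)$ and $c_\xi(x,z)=c_\xi(x,y)+c_\xi(y,z)$. For a morphism $u$ of arrangement complements, $u_*c_\xi(x,y)=c_\xi(u(x),u(y))$.

(2) For a unit $u$ on $X$ we have $\langle u,c_{e_0}(x,y)\rangle=\val(u(y)/u(x))$.

(3) Fix $b\in X(L)$, and let $\xi$ have length at most $m$. There is a polynomial map $P_\xi$ of degree at most $m$, independent of $z$, such that
\[
c_\xi(b,z)=P_\xi\big((c_e(b,z))_e\big).
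\]
Here $e$ runs over the generators occurring in $\xi$, and the variable $u_e$ of $P_\xi$ ranges over $\fh_{\deg e}(X)$. The part of $P_\xi$ of degree $m$ is $(-1)^{m-1}\xi^{(m)}((u_e)_e)$.

(4) Fix $b$, $\tau$ and $n$. There is an isomorphism of varieties, independent of $z$, from $\prod_{k\leq n}\fh_k(X)$ to the group of group-like elements of $\cU(X)$ modulo degrees $>n$, which sends $(c_{e_{k,\tau}}(b,z))_{k\leq n}$ to $\tau\gamma(b,z)$.
\end{lemma}

\begin{proof}
Composition, the coproduct and $u_*$ are Galois-equivariant, so they commute with $\fg$. In particular
\[
\xi_{x,z}(\alpha\alpha')=\xi_{x,y}(\alpha)\alpha'+\alpha\,\xi_{y,z}(\alpha'),
\]
and $\xi_{x,y}$ sends the group-like element $1$ to a primitive element. This proves (1). Part (2) follows from (1) applied to $u/u(x):X\to\mathbb G_m$, because the quotient of $\Pi(1,q)$ in degrees $\leq1$ is the Kummer extension attached to $q$.

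Let $D_\xi=\xi_{b,b}$. This is a derivation of $\cU(X)$ that preserves $\fh(X)$ and does not depend on $z$. Writing $c_\xi=c_\xi(b,z)$, we have $\xi_{b,z}(\alpha)=D_\xi(\alpha)+\alpha c_\xi$. Hence
\[
c_{[\xi,\xi']}=D_\xi(c_{\xi'})-D_{\xi'}(c_\xi)-[c_\xi,c_{\xi'}],
\]
and (3) follows by induction on the length.

Finally, $\tau\gamma(b,z)$ is the value at $1$ of the exponential of the operator $\alpha\mapsto\sum_k(D_{e_{k,\tau}}(\alpha)+\alpha c_{e_{k,\tau}})$. This value remains group-like if the $c_{e_{k,\tau}}$ are replaced by arbitrary elements $u_k\in\fh_k(X)$. The part of degree $k$ of its logarithm is $u_k$ plus a polynomial in $u_1,\dots,u_{k-1}$. A triangular map of this kind is an isomorphism, which proves (4).
\end{proof}

\subsection{Construction of solutions}
The letters of $S=S(z)$ are units on $X_n$. For three non-zero vectors $v,v',v_0$ in a plane of $V$ we have
\[
\dlog v\wedge\dlog v'=(\dlog v-\dlog v')\wedge\dlog v_0 .
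\]
Since $S$ is balanced, it is therefore an integrable tensor on $X_n$.

\begin{proposition}\label{prop:sol}
Let $\xi\in\fg_n$. There is a unique function $f_\xi:X_n(L)\to E$ that satisfies $(E_n)$ on $Z_n(L)$ and is such that
\[
f_\xi(y)-f_\xi(x)=\langle S,c_\xi(x,y)\rangle\qquad\text{for all }x,y\in X_n(L).
\]
It depends linearly on $\xi$. If $\xi\in\fg^J$, then $f_\xi$ is a polynomial in the $\val(x_i-x_j)$ and the coordinates of the $\tau\gamma(b,x)$ with $\tau\in J$, for any base point $b$. In particular it is then locally $J$-analytic.
\end{proposition}

\begin{proof}
Put $\phi(x)=\langle S,c_\xi(b,x)\rangle$. We claim that
\[
\Psi(x,y)=\phi(y)-\phi(x)-\sum_s\epsilon(s)\,\phi\big(s(y)/s(x)\big)
\]
is constant on $Z_n(L)$. Inside $X_n\times X_n$, the set $Z_n$ is defined by the conditions $s_k(y)s_l(x)\neq s_l(y)s_k(x)$ for $k\neq l$. So if we fix either $x$ or $y$ in $X_n(L)$, the corresponding slice $Y$ of $Z_n$ is an arrangement complement. The formulas $x$, $y$ and $s(y)/s(x)$ define morphisms $Y\to X_n$. By Lemma \ref{lem:c}~(1), the difference of the values of $\Psi$ at two points of $Y(L)$ is the pairing of an element of $\fh_n(Y)$ with
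\[
S(y)-S(x)-\sum_s\epsilon(s)\,S\big(s(y)/s(x)\big)\in\Omega(Y)^{\otimes n}.
\]
Apply Lemma \ref{lem:path} to $m=S$ and the function field of $Y$. It shows that this tensor is a sum of shuffle products of tensors of positive length with factors in $\Omega(Y)$. Such products annihilate the free Lie algebra on $\Omega(Y)^\vee$, which maps onto $\fh(Y)$. So $\Psi$ is constant on each slice. Any two points $(x,y)$ and $(x',y')$ of $Z_n(L)$ are linked through $(x,y'')$ and $(x',y'')$ for a generic $y''$. This proves the claim.

Since $\sum_s\epsilon(s)=1$, the function $\phi+\kappa$ satisfies $(E_n)$ for exactly one constant $\kappa$, namely the value of $\Psi$. This gives existence, uniqueness and linearity. The remaining assertions follow from Lemma \ref{lem:c}~(2)--(4) and Proposition \ref{prop:tiny}.
\end{proof}

For $\xi=\xi_1+\cdots+\xi_n$ with $\xi_k\in\fg_k$, put
\begin{equation}\label{eq:F}
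F_\xi(x)=\sum_{k=1}^nf_{\xi_k}(x_{n-k+1},\dots,x_n).
\end{equation}
By Lemma \ref{lem:contr} we have $F_\xi\in\Sol_n$. Since $F_\xi$ is continuous, it satisfies $(E_n)$ on all of $Z_n(L)$. For example, $F_{e_0}(x)=\val(x_n)$.

\section{Classification of the solutions}\label{sec:class}

\noindent In this section we show that the functions $F_\xi$ are independent, and we deduce the results of the introduction.

\subsection{Independence}
Step (b) below is a form of Kim's argument for the Zariski density of the unipotent Albanese map \cite{Kim}, with the embeddings of $L$ treated as independent variables.

\begin{proposition}\label{prop:indep}
Let $\xi\in\fg_1\oplus\cdots\oplus\fg_n$. If $F_\xi$ is locally $J$-analytic, then $\xi\in\fg^J$.
\end{proposition}

\begin{proof}
We may assume $\xi\neq0$. Let $m$ be maximal with $\xi^{(m)}\neq0$. It suffices to prove that $\xi^{(m)}\in\fg^J$. Indeed, by Proposition \ref{prop:sol} we can then subtract $\xi^{(m)}$ and use induction on $m$.

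(a) Choose distinct $a_1,\dots,a_n\in L$. Let $Y=\mathbb A^1\setminus\{a_1,\dots,a_n\}$, with coordinate $z$ and a base point $b$. The algebra $\cU(Y)$ is free on the elements $t_i$ dual to the units $z-a_i$. The morphism $Y\to X_k$ given by $z\mapsto(a_i-z)_{i>n-k}$ pulls $S$ back to $[z-a_{n-k+1}|\cdots|z-a_n]$, because every other word acquires a constant letter.

Let $\ell$ be the linear form on $\cU(Y)$ that adds the coefficients of the monomials $t_{n-k+1}\cdots t_n$ for $1\leq k\leq n$. Then
\[
F_\xi(a_1-z,\dots,a_n-z)=\ell(c_\xi(b,z))+\text{const}.
\]
Put $t_+=t_1+\cdots+t_n$. For $|z|$ large, Lemma \ref{lem:c}~(2) gives $c_{e_0}(b,z)=\val(z)t_++\text{const}$. By Lemma \ref{lem:c}~(3), for such $z$ we have
\[
\ell(c_\xi(b,z))=P\big(\val(z),(c_{e_{k,\tau}}(b,z))_{k\leq n,\,\tau}\big).
\]
Here $P(r,u)$ is a polynomial in $r\in E$ and $u=(u_{k,\tau})\in\prod_{k,\tau}\fh_k(Y)$. Its part of degree $m$ is
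\begin{equation}\label{eq:top}
(-1)^{m-1}\,\ell\big(\xi^{(m)}(rt_+,u)\big),
\end{equation}
where $rt_+$ is substituted for $e_0$ and $u_{k,\tau}$ for $e_{k,\tau}$.

(b) We show that $P$ does not involve the $u_{k,\tau}$ with $\tau\notin J$. Fix $z_0$ with $|z_0|$ large. Near $z_0$, the coordinates of $(c_{e_{k,\tau}}(b,z))_{k\leq n}$ are power series in $Z_\tau=\tau(z-z_0)$. Substituting them defines a homomorphism
\[
j_\tau:\mathcal O\Big(\prod_{k\leq n}\fh_k(Y)\Big)\longrightarrow E[[Z_\tau]].
\]
This map is injective. Indeed, by Lemma \ref{lem:c}~(4) and Proposition \ref{prop:tiny}, it is identified with the evaluation at $\tau I(z_0,z)$ of polynomial functions on the group of group-like elements. By the shuffle relations, each such function is a linear combination of the coefficients of monomials. The coefficients of $I(z_0,z)$ are the iterated integrals of the forms $dz/(z-a_i)$, and they are linearly independent power series by Chen's theorem \cite{Ch}.

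Write $P(\val(z_0),u)=\sum_iP_iP'_i$, where the $P_i$ are linearly independent polynomials in the variables with $\tau\in J$, and the $P'_i$ are polynomials in the other variables. The expansion of a locally $\Q_p$-analytic function in the $Z_\tau$ is unique, and by hypothesis ours involves only the $Z_\tau$ with $\tau\in J$. Since the $j_\tau$ are injective, each $P'_i$ is constant. This holds for infinitely many values of $\val(z_0)$, which proves the assertion.

(c) Expand $\xi^{(m)}$ in the free associative algebra on the generators of $\fg$. Let $e^1\cdots e^m$ be a monomial with coefficient $\kappa\neq0$, and let $k$ be its degree. Cut $\{n-k+1,\dots,n\}$ into consecutive blocks $I_1,\dots,I_m$ with $|I_j|=\deg e^j$. Let $h_j\in\fh(Y)$ be the left-normed bracket of the $t_i$, $i\in I_j$, taken in increasing order. In $h_j$ the increasing monomial has coefficient one. For each generator $e\neq e_0$ substitute
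\[
u_e=\sum_{j:\,e^j=e}r_jh_j,
\]
with independent scalars $r_j$.

Let $\nu$ be the number of indices $j$ with $e^j=e_0$. Consider the coefficient of $r^\nu\prod_{e^j\neq e_0}r_j$ in $\ell(\xi^{(m)}(rt_+,u))$. It comes from products, in some order, of $\nu$ factors $t_+$ and of the $h_j$ with $e^j\neq e_0$. Such a product has degree $k$. It contains $t_{n-k+1}\cdots t_n$ only if each $h_j$ occupies the positions of its own block, and this determines the order. So the coefficient equals $\kappa$.

If some $e^j$ were of the form $e_{k',\tau}$ with $\tau\notin J$, then \eqref{eq:top} would involve $u_{k',\tau}$, contrary to (b). Hence the Lie polynomial $\xi^{(m)}$ involves only generators of $\fg^J$, and it lies in $\fg^J$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
The map $\xi\mapsto F_\xi$ of \eqref{eq:F} is an isomorphism $\fg_1\oplus\cdots\oplus\fg_n\xrightarrow{\sim}\Sol_n$, and it has the properties (1) and (2) of Theorem \ref{thm:intro}.
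\end{theorem}

\begin{proof}
Suppose that $F_\xi$ vanishes almost everywhere. It is continuous, so it is zero. Proposition \ref{prop:indep} with $J=\emptyset$ gives $\xi\in Ee_0$. Since $F_{e_0}=\val(x_n)$, we get $\xi=0$. Thus the map is injective, and it is surjective by Theorem \ref{thm:upper}. Properties (1) and (2) follow from Propositions \ref{prop:sol} and \ref{prop:indep}.
\end{proof}

\begin{corollary}\label{cor:five}
Let $g:L\setminus\{0,1\}\to E$ be measurable. Then $g$ satisfies \eqref{eq:five} almost everywhere if and only if, almost everywhere,
\begin{equation}\label{eq:g}
g(z)=\sum_{\tau\in\Sigma}a_\tau\,\tau(D(z))+\beta(z,1-z)
\end{equation}
for some $a_\tau\in E$ and some continuous alternating bilinear map $\beta:L^\times\times L^\times\to E$. The $a_\tau$ and $\beta$ are unique.
\end{corollary}

\begin{proof}
The map $g\mapsto g(x_1/x_2)$ embeds the solutions of \eqref{eq:five} in $\Sol_2$. Its image meets trivially the $(d+1)$-dimensional space of solutions $\chi(x_2)$ with $\chi\in\Hom_{\mathrm{cont}}(L^\times,E)$. By Theorem \ref{thm:main}, the solutions of \eqref{eq:five} therefore form a space of dimension at most $\dim\fg_2=d+\binom{d+1}2$.

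The functions \eqref{eq:g} are solutions. For $D$ this is \cite[\S6]{Col}, and for $\beta$ it is the classical five-term identity for $z\wedge(1-z)$. The parameters $(a_\tau,\beta)$ range over a space of dimension $d+\binom{d+1}2$. So it remains to prove uniqueness.

Suppose that the right side of \eqref{eq:g} is zero. For a principal unit $w$ write $\beta(z,w)=\sum_\tau\beta_\tau(z)\,\tau(\log w)$, and put $\chi_\tau=\beta_\tau+\frac12a_\tau\,\tau\circ\log$. For $|z|<1$ we have
\[
\sum_\tau\big(a_\tau\,\tau(\Li_2(z))+\chi_\tau(z)\,\tau(\log(1-z))\big)=0.
\]
Replace $z$ by $p^{p^j}z$, divide by $p^{p^j}$, and let $j\to\infty$. This gives
\[
\sum_\tau(a_\tau-\chi_\tau(z))\,\tau(z)=0\qquad\text{for all }z\in L^\times .
\]
The summands are generalized eigenvectors for translation by $L^\times$, with distinct characters $\tau$. So each of them is zero. Taking $z=1$ gives $a_\tau=0$, and then $\beta_\tau=0$. Thus $\beta$ factors through $\val$ in both variables, and it vanishes because it is alternating.
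\end{proof}

\begin{remark}\label{rem:final}
(i) Let $\fg'$ be the graded Lie algebra, over $E$, of the Tannakian category of mixed Tate representations of $\Gal_L$. It has $\dim H^1(\Gal_L,\Q_p(k))=d_k$ generators in degree $k$, so $\dim\fg'_k\leq\dim\fg_k$. The action of \S\ref{sec:polylog} defines a map $\fg\to\fg'$, and $F_\xi$ depends only on the image of $\xi$. By Theorem \ref{thm:main} this map is injective, hence an isomorphism.

(ii) Both inequalities of Theorem \ref{thm:upper} are equalities. So every Borel linear form on $H_1(\GL_n(L),\St\otimes\St)$ with values in $E$ comes from a $p$-adic multiple polylogarithm. This agrees with the relation between this homology group and mixed Tate motives studied in \cite{KRS}. Our argument gives no information about the linear forms that are not measurable.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bes} A. Besser, \emph{Coleman integration using the Tannakian formalism}, Math. Ann. 322 (2002).

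\bibitem{Bet} L. A. Betts, \emph{Local constancy of pro-unipotent Kummer maps}, Proc. Lond. Math. Soc. 127 (2023); arXiv:2203.03701.

\bibitem{BS} L. A. Betts and J. Stix, \emph{Galois sections and $p$-adic period mappings}, Ann. of Math. 201 (2025).

\bibitem{Bl} S. Bloch, \emph{Higher regulators, algebraic $K$-theory, and zeta functions of elliptic curves}, CRM Monograph Series 11, Amer. Math. Soc., 2000.

\bibitem{CW} W. Casselman and D. Wigner, \emph{Continuous cohomology and a conjecture of Serre's}, Invent. Math. 25 (1974).

\bibitem{CDG} S. Charlton, C. Duhr and H. Gangl, \emph{Clean single-valued polylogarithms}, SIGMA 17 (2021).

\bibitem{CRR} S. Charlton, D. Radchenko and D. Rudenko, \emph{Multiple polylogarithms and the Steinberg module}, arXiv:2505.02202.

\bibitem{CU} A. Chatzistamatiou and S. \"Unver, \emph{On $p$-adic periods for mixed Tate motives over a number field}, Math. Res. Lett. 20 (2013).

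\bibitem{Ch} K.-T. Chen, \emph{Iterated path integrals}, Bull. Amer. Math. Soc. 83 (1977).

\bibitem{Col} R. Coleman, \emph{Dilogarithms, regulators and $p$-adic $L$-functions}, Invent. Math. 69 (1982).

\bibitem{Cz} P. Colmez, \emph{Int\'egration sur les vari\'et\'es $p$-adiques}, Ast\'erisque 248 (1998).

\bibitem{De} P. Deligne, \emph{Le groupe fondamental de la droite projective moins trois points}, in Galois groups over $\Q$, MSRI Publ. 16, Springer, 1989.

\bibitem{Di} Y. Ding, \emph{Simple $\mathcal L$-invariants for $\GL_n$}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem{EG} P. Elbaz-Vincent and H. Gangl, \emph{On poly(ana)logs I}, with an appendix by M. Kontsevich, Compositio Math. 130 (2002).

\bibitem{FM} H. Federer and A. P. Morse, \emph{Some properties of measurable functions}, Bull. Amer. Math. Soc. 49 (1943).

\bibitem{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{$E_\infty$-cells and general linear groups of infinite fields}, arXiv:2005.05620.

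\bibitem{Go} A. B. Goncharov, \emph{Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. 114 (1995).

\bibitem{Kim} M. Kim, \emph{The unipotent Albanese map and Selmer varieties for curves}, Publ. Res. Inst. Math. Sci. 45 (2009).

\bibitem{Ko} T. Kohno, \emph{On the holonomy Lie algebra and the nilpotent completion of the fundamental group of the complement of hypersurfaces}, Nagoya Math. J. 92 (1983).

\bibitem{KRS} A. Kupers, D. Rudenko and I. Sierra, \emph{The Goncharov Lie coalgebra of a field}, arXiv:2606.23863.

\bibitem{Lo} J.-L. Loday, \emph{Cyclic homology}, second edition, Springer, 1998.

\bibitem{MNP} J. Miller, R. Nagpal and P. Patzt, \emph{Stability in the high-dimensional cohomology of congruence subgroups}, Compos. Math. 156 (2020).

\bibitem{MPW} J. Miller, P. Patzt and J. C. H. Wilson, \emph{On rank filtrations of algebraic $K$-theory and Steinberg modules}, preprint (2023).

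\bibitem{Or} S. Orlik, \emph{On extensions of generalized Steinberg representations}, J. Algebra 293 (2005).

\bibitem{PR} B. Perrin-Riou, \emph{Repr\'esentations $p$-adiques ordinaires}, Ast\'erisque 223 (1994).

\bibitem{Pi} T. Pirashvili, \emph{Hodge decomposition for higher order Hochschild homology}, Ann. Sci. \'Ec. Norm. Sup\'er. 33 (2000).

\bibitem{Sc} B. Schraen, \emph{Repr\'esentations localement analytiques de $\GL_3(\Q_p)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem{Sh} K. Shimizu, \emph{A $p$-adic monodromy theorem for de Rham local systems}, Compos. Math. 158 (2022).

\bibitem{Vo} V. Vologodsky, \emph{Hodge structure on the fundamental group and its application to $p$-adic integration}, Mosc. Math. J. 3 (2003); arXiv:math/0108109.

\bibitem{Wi} D. Wigner, \emph{Algebraic cohomology of topological groups}, Trans. Amer. Math. Soc. 178 (1973).

\bibitem{Wo} Z. Wojtkowiak, \emph{A note on functional equations of the $p$-adic polylogarithms}, Bull. Soc. Math. France 119 (1991).

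\end{thebibliography}

\end{document}
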